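\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\renewcommand\P{\mathbf P}
\newcommand\E{\mathbf E}
\newcommand\HS{\mathrm{HS}}
\newcommand\dist{\operatorname{dist}}
\newcommand\CA{\mathcal A}
\newcommand\CB{\mathcal B}
\newcommand\CH{\mathcal H}
\newcommand\CS{\mathcal S}
\newcommand\CY{\mathcal Y}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Eigenvalue gaps without moment assumptions]{Random matrices: optimal tail bounds for eigenvalue gaps without moment assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
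For a real symmetric random matrix with independent entries, we bound the probability that $\lambda_{i+l}-\lambda_i\le\delta n^{-1/2}$ by $O(\delta^{l(l+3)/2}+e^{-cn})$. The exponent is that of the GOE. The entries may be discrete, heavy-tailed, non-centered and differently distributed. We require only that they are non-degenerate, and that the geometric mean distance from $\lambda_i$ to the spectrum is of order at most $\sqrt n$. In particular, a second moment suffices throughout the bulk. We also show that no finite number of moments suffices for the extreme eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M_n=(\xi_{ij})$ is a real symmetric $n\times n$ random matrix whose entries on and above the diagonal are independent. Its eigenvalues are $\lambda_1\le\dots\le\lambda_n$ and its gaps are $\delta_i:=\lambda_{i+1}-\lambda_i$. Our standing assumption is that, for some fixed $K\ge2$,
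\begin{equation}\label{nondeg}
\P\big(K^{-1}\le|\xi_{ij}-\xi_{ij}'|\le K\big)\ge K^{-1}\qquad(i<j),
\end{equation}
where $\xi'_{ij}$ is an independent copy of $\xi_{ij}$. Every non-constant random variable satisfies this for some $K$. Three examples should be kept in mind.

{\it Wigner matrices.} The entries above the diagonal are iid with mean zero and variance one, and the diagonal entries are iid with mean zero and finite variance. No higher moment is assumed.

{\it Random graphs.} $M_n$ is the adjacency matrix of $G(n,p)$ with $0<p<1$ fixed, or of any graph with independent edges whose probabilities are bounded away from $0$ and $1$.

{\it Matrices with arbitrary mean.} Condition \eqref{nondeg} is unchanged when a deterministic symmetric matrix is added to $M_n$.

In this normalization a typical gap has order $n^{-1/2}$. For the GOE, the probability that $l+1$ consecutive eigenvalues lie within $\delta n^{-1/2}$ of each other vanishes like $\delta^{l(l+3)/2}$: there are $l$ differences, and the Vandermonde factor has degree $l(l+1)/2$. For discrete entries an error term $e^{-cn}$ is unavoidable, since $l+2$ rows may coincide.

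\begin{question}\label{q}
For which matrices and which indices $i$ does one have $\P(\delta_i\le\delta n^{-1/2})=O(\delta^2+e^{-cn})$, and the analogous bound for $\lambda_{i+l}-\lambda_i$?
\end{question}

We first recall earlier work. For smooth entries, level repulsion with the Gaussian exponents was proved by Erd\H os, Schlein and Yau \cite{ESY}; see \cite[Appendix B]{BEYY} for the real case. The smallest gaps were shown to be universal by Bourgade \cite{Bou} under a smoothness assumption, and by Zhang \cite{Zh} for complex entries with sufficiently many atoms.

For general discrete entries, Tao and Vu \cite{TV} showed that the spectrum is simple with high probability. Nguyen, Tao and Vu \cite{NTV} then proved, for sub-gaussian Wigner matrices, that
\begin{equation}\label{ntv}
\sup_i\P(\delta_i\le\delta n^{-1/2})=O(\delta/\sqrt\alpha)\qquad(n^{-c}\le\alpha\le c,\ \ \delta\ge n^{-c/\alpha}).
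\end{equation}
They also obtained an exponent $c_l\ge(l^2+2l)/3$ for $\lambda_{i+l}-\lambda_i$, and the bound $n^{o(1)}\delta$ for $G(n,p)$ at polynomial scales. With only $2+\varepsilon$ moments, their result is that for each $A$ there is a $B$ with $\P(\delta_i\le n^{-B})=O(n^{-A})$.

Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS2} reached exponentially small scales. For iid centered sub-gaussian entries they bounded $\P(\lambda_{i+l}-\lambda_i\le\delta n^{-1/2})$ by $(C\delta)^l+2e^{-cn}$. Song and Wang \cite{SW} obtained $(C\delta)^{l(l+1)/2}+e^{-cn}$ for sub-gaussian entries that need not be identically distributed. Both results allow $l$ to grow with $n$, and both are linear in $\delta$ for a single gap.

In neighbouring problems, light tails are known to be unnecessary. Livshyts, Tikhomirov and Vershynin \cite{LTV} bounded the least singular value of a non-symmetric matrix under a second moment condition. Liang, Yu and Yu \cite{LYY} bounded the singularity probability of a symmetric matrix with no moment condition. Our aim is to answer Question \ref{q} in similar generality.

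\section{Main results}

Define the logarithmic potential of the spectrum at $\lambda_i$ by
$$\Phi_i:=\frac1n\sum_{j=1}^n\log\Big(1+\frac{(\lambda_j-\lambda_i)^2}{n}\Big).$$

\begin{theorem}[Optimal repulsion]\label{main}
For every $K\ge2$ and $l\ge1$ there are $C,c>0$ such that the following holds. If $M_n$ satisfies \eqref{nondeg}, then for all $1\le i\le n-l$ and all $\delta\ge0$,
$$\P\big(\lambda_{i+l}-\lambda_i\le\delta n^{-1/2}\text{ and }\Phi_i\le K\big)\le C\delta^{l(l+3)/2}+Ce^{-cn}.$$
\end{theorem}

The theorem has no moment hypothesis. A second moment is enough to control $\Phi_i$.

\begin{corollary}[Second moment]\label{second}
Assume \eqref{nondeg} and $\sum_{i,j}\E\xi_{ij}^2\le Kn^2$. Then for all $1\le i\le n-l$ and $\delta\ge0$,
\begin{equation}\label{secondeq}
\P\big(\lambda_{i+l}-\lambda_i\le\delta n^{-1/2}\text{ and }|\lambda_i|\le K\sqrt n\big)=O(\delta^{l(l+3)/2}+e^{-cn}).
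\end{equation}
If $\varepsilon n\le i\le(1-\varepsilon)n$ for a fixed $\varepsilon>0$, the condition on $|\lambda_i|$ may be omitted. In particular, for such $i$,
$$\P(\delta_i\le\delta n^{-1/2})=O(\delta^2+e^{-cn}).$$
\end{corollary}

\begin{proof}
Let $r_j$ be the rows of $M_n$. Each independent entry lies in at most two rows. Hadamard's inequality and Finner's generalized H\"older inequality \cite{Fin} therefore give
$$\E\det(1+M_n^2/n)^{1/2}\le\E\prod_j\big(1+\|r_j\|^2/n\big)^{1/2}\le\prod_j\big(1+\E\|r_j\|^2/n\big)^{1/2}\le(1+K)^{n/2}.$$
So $\sum_j\log(1+\lambda_j^2/n)=O(n)$ with probability at least $1-e^{-n}$. On this event, $|\lambda_i|=O(\sqrt n)$ implies $\Phi_i=O(1)$. If $\varepsilon n\le i\le(1-\varepsilon)n$, then at least $\varepsilon n$ eigenvalues have modulus at least $|\lambda_i|$, which forces $|\lambda_i|=O(\sqrt n)$. Now apply Theorem \ref{main} with a larger $K$.
\end{proof}

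One would like to drop the restriction on $\lambda_i$ altogether. This is impossible, even for Wigner matrices, and even if one asks only for the linear bound \eqref{ntv} at polynomial scales.

\begin{theorem}[Failure at the extreme eigenvalues]\label{counter}
For every $p\ge2$ there is a symmetric random variable $\xi$, with variance one and $\E|\xi|^p<\infty$, that has the following property. Let the entries $\xi_{ij}$, $i\le j$, be iid copies of $\xi$. For every $\varepsilon>0$ there is $C_0>0$ such that, for $\delta=n^{-C_0}$ and all large $n$,
$$\P(\delta_{n-1}\le\delta n^{-1/2})\ge\delta^{\varepsilon}.$$
\end{theorem}

We treat only real matrices and fixed $l$. We do not determine the dependence of the constants on $l$, and we do not address the larger natural scale of the gaps near a spectral edge.

\section{Applications}

\subsection{Light tails}
If $\|M_n\|=O(\sqrt n)$ outside an exponentially unlikely event, as for sub-gaussian Wigner matrices, then \eqref{secondeq} holds for every $i$ without the condition on $\lambda_i$. Thus \eqref{ntv} improves to $O(\delta^2+e^{-cn})$ for all $\delta\ge0$.

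Suppose only that the entries of a Wigner matrix have finite moments of all orders. Then $\P(\|M_n\|>C\sqrt n)=O(n^{-A})$ for every $A$; to see this, truncate at $n^{1/4}$ and combine \cite{Lat} with Talagrand's inequality. Hence for every fixed $C_0$,
$$\sup_i\P(\lambda_{i+l}-\lambda_i\le\delta n^{-1/2})=O(\delta^{l(l+3)/2})\qquad(\delta\ge n^{-C_0}).$$
By Theorem \ref{counter}, no finite number of moments can replace this hypothesis.

\subsection{Random graphs}
Corollary \ref{second} applies to all the random graphs in the introduction. For $G(n,p)$, all eigenvalues except $\lambda_n$ are $O(\sqrt n)$ with probability $1-O(e^{-n})$. So the bound $O(\delta^{l(l+3)/2}+e^{-cn})$ holds for every $i\le n-l$.

\subsection{The minimum gap}
A union bound over $i$ gives the following. Its last assertion uses the Bai--Yin theorem \cite{BY}.

\begin{corollary}
Under the hypotheses of Corollary \ref{second}, the probability that two eigenvalues in $[-K\sqrt n,K\sqrt n]$ are within $t/n$ of each other is $O(t^2+e^{-cn})$. For Wigner matrices with finite fourth moment, $\P(\min_i\delta_i\le t/n)=O(t^2)+o(1)$.
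\end{corollary}

The scale $1/n$ is that of the smallest gap of the GOE \cite{FTW}.

\section{Proof strategy}

Following \cite{NTV}, we delete a row and use interlacing. There, a small gap forces the deleted row to be almost orthogonal to eigenvectors of the minor. We use in addition that a quadratic form in that row must be small. The main task is to show that these conditions behave as they would for a Gaussian row.

\subsection{Reduction to random signs}

\begin{definition}
A \emph{weight} is a vector $d\in\R^n$ with coordinates in $\{0\}\cup[1/K,K]$, at least $n/K$ of which are nonzero. An index $i$ is \emph{active} for $d$ if $d_i\ne0$.

A \emph{$K$-model} is a symmetric matrix $M=F+W$, where $F$ is deterministic and $W_{ij}=d_{ij}\epsilon_{ij}$. Here the $\epsilon_{ij}$, $i<j$, are independent uniform signs, the $d_{ij}=d_{ji}$ are deterministic, $d_{ii}=0$, and:
\begin{itemize}
\item[(M1)] every row of $(d_{ij})$ is a weight;
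\item[(M2)] if $S,I\subset[n]$ and $|S||I|\ge Kn$, then $d_{ji}\ne0$ for at least $|S||I|/K$ pairs $(j,i)\in S\times I$;
\item[(M3)] $\det(1+F^2/n)\le e^{Kn}$.
\end{itemize}
\end{definition}

In a $K$-model, $\|W\|=O(\sqrt n)$ with probability $1-O(e^{-n})$. For large $n$, deleting a row and the corresponding column leaves a $2K$-model.

\begin{theorem}\label{signs}
For a $K$-model, fixed $l\ge0$, and all $1\le i\le n-l$ and $\delta>0$,
$$\P\big(\lambda_{i+l}-\lambda_i\le\delta n^{-1/2},\ |\lambda_i|\le K\sqrt n\big)\ll\delta^{l(l+3)/2}+e^{-cn}.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{signs}]
Generate each off-diagonal entry by drawing two independent copies and choosing one with a fair coin. If their distance lies in $[1/K,K]$, let $F_{ij}$ be their midpoint and $d_{ij}$ half their distance. Otherwise, and on the diagonal, put $F_{ij}=\xi_{ij}$ and $d_{ij}=0$. Given $F$ and $(d_{ij})$, we have $M_n=F+W$ with independent signs.

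By Chernoff's inequality, (M1) and (M2) hold with a larger constant $K'$ outside an event of probability $O(e^{-cn})$. For (M2), each of the at most $4^n$ pairs $S,I$ fails with probability at most $e^{-c'K'n}$, where $c'$ depends only on $K$.

Condition on such $F$ and $(d_{ij})$, and subtract $\lambda_i(F)$ from both $F$ and $M_n$. This changes neither the gaps nor $\Phi_i$. On the event $\|W\|=O(\sqrt n)$, Weyl's inequality gives $|\lambda_i|=O(\sqrt n)$. It also shows that $\Phi_i\le K$ can occur on this event only if $F$ satisfies (M3) with a larger constant. So Theorem \ref{signs} applies.
\end{proof}

\subsection{Reduction to one row}

\begin{theorem}[Adding one row]\label{row}
Fix $m,L\ge1$. Let $M$ be a $K$-model. Let $X=x+D\epsilon$, where $x\in\R^n$ is deterministic, $D$ is the diagonal matrix of a weight $d$, and $\epsilon$ is a vector of independent signs, independent of $M$. With probability $1-O(e^{-cn})$, the matrix $M$ has the following property.

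Let $|E|\le K\sqrt n$ and $e^{-cn}\le\delta\le1$. Let $V_0$ be the span of $m$ orthonormal eigenvectors with eigenvalues in $[E-1,E+1]$.
\begin{itemize}
\item[(i)] We have $\P_X(\|P_{V_0}X\|\le L\delta)\ll\delta^m$.
\item[(ii)] Suppose that the other $n-m$ eigenvalues are at distance at least $\delta n^{-1/2}$ from $E$. Let $G$ be $(M-E)^{-1}$ on $V_0^\perp$ and zero on $V_0$. Then, uniformly in $w\in\R$, the event
\begin{equation}\label{event}
\|P_{V_0}X\|\le L\delta,\qquad|X^TGX-w|\le L\delta\sqrt n,\qquad L^{-1}\sqrt n\le\|GX\|\le L\sqrt n
\end{equation}
has $\P_X$-probability $O(\delta^{m+1})$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{signs}, assuming Theorem \ref{row}]
We induct on $l$, for all $K$ at once. The case $l=0$ is trivial. We may assume $e^{-cn}\le\delta\le1$, and we put $\eta=\delta n^{-1/2}$.

Suppose that the event in Theorem \ref{signs} occurs, and let $u_i,\dots,u_{i+l}$ be orthonormal eigenvectors for $\lambda_i,\dots,\lambda_{i+l}$. Outside an event of probability $O(e^{-cn})$, Lemma \ref{comp} below and Markov's inequality give $\gg n$ indices $k$ for which the $k$th coordinates $b_j$ of the $u_j$ satisfy
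\begin{equation}\label{coord}
|b_i|\gg n^{-1/2},\qquad\max_{i\le j\le i+l}|b_j|\ll n^{-1/2}.
\end{equation}
Averaging over $k$, it suffices to bound the probability of our event together with \eqref{coord}, for one fixed $k$.

Let $M'$ be the minor obtained by deleting index $k$, with eigenvalues $\mu_j$. Let $X$ be the deleted column without its diagonal entry, and write $u_j=(u_j',b_j)$. By interlacing, $\mu_i,\dots,\mu_{i+l-1}\in[\lambda_i,\lambda_{i+l}]$. Put $E=\mu_i$, and let $V_0$ be the span of eigenvectors for these $l$ eigenvalues. Both $E$ and $V_0$ depend only on $M'$. We have
\begin{equation}\label{top}
(M'-\lambda_j)u_j'=-b_jX.
\end{equation}
Taking $j=i$ shows that $|\langle v,X\rangle|\ll\delta$ for every unit eigenvector $v$ of $M'$ whose eigenvalue is within $3\eta$ of $E$. If there are at least $l+1$ such eigenvalues, then $X$ lies in the event of Theorem \ref{row}(i) with $m=l+1$.

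Suppose there are exactly $l$. Let $G(\lambda)$ be $(M'-\lambda)^{-1}$ on $V_0^\perp$ and zero on $V_0$, and let $G=G(E)$. Then $\|G(\lambda_j)X\|$ is within a factor $2$ of $\|GX\|$, and \eqref{top} gives
$$P_{V_0^\perp}u_j'=-b_jG(\lambda_j)X.$$
Taking $j=i$ yields $\|GX\|\ll\sqrt n$. Some unit vector in the span of the $l+1$ vectors $u_j$ is orthogonal to $V_0$, so $1\ll\max_j|b_j|\,(1+\|GX\|)$. Hence $\|GX\|\gg\sqrt n$.

The $k$th row of the eigenvector equation for $u_i$ reads
$$b_i\big(F_{kk}-\lambda_i-X^TG(\lambda_i)X\big)=-\langle P_{V_0}X,u_i'\rangle=O(\delta).$$
Moreover $|X^T(G(\lambda_i)-G)X|\le\eta\|G(\lambda_i)X\|\|GX\|\ll\delta\sqrt n$. Thus \eqref{event} holds with $m=l$, $w=F_{kk}-E$ and $L=O(1)$.

In both cases, Theorem \ref{row} bounds the conditional probability given $M'$ by $O(\delta^{l+1})$, outside a set of minors of probability $O(e^{-cn})$. The minor must also satisfy $\mu_{i+l-1}-\mu_i\le\eta$ and $|\mu_i|\le2K\sqrt{n-1}$. By induction this has probability $O(\delta^{(l-1)(l+2)/2}+e^{-cn})$. Finally, $(l-1)(l+2)/2+l+1=l(l+3)/2$.
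\end{proof}

Theorem \ref{row} has two ingredients. Section \ref{sec:arith} shows that approximately invariant subspaces of $M$ have no arithmetic structure. In place of the usual nets it uses a volume computation, which needs only the determinant bound (M3). Section \ref{sec:row} uses this to remove the high frequencies from the joint law of the forms in \eqref{event}. We can then replace signs by Gaussians, for which a short direct argument is available.

\subsection{Notation}

We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$. Constants $C,c>0$ depend only on fixed parameters and may change from line to line, and $n$ is always large. The norm $\|\cdot\|$ is Euclidean or operator, and $P_V$ is the orthogonal projection onto $V$. Subscripts such as $u_I$ denote restriction to a set of coordinates or rows. We put $e(t)=e^{\pi it}$ and $\|t\|_\T=\dist(t,\Z)$, and we note that
\begin{equation}\label{psi}
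|\cos\pi t|\le\psi(t):=\tfrac34+\tfrac14\cos2\pi t\le\exp(-2\|t\|_\T^2).
\end{equation}

We use three standard facts. First, let $Y$ have independent, centered, uniformly sub-gaussian coordinates of variance one. Then for every matrix $A$ and vector $y$ \cite{RV13},
\begin{equation}\label{hw}
\begin{aligned}
\P(\|AY\|>\|A\|_\HS+t)&\le2e^{-ct^2/\|A\|^2},\\
\P(\|AY-y\|<\tfrac12\|A\|_\HS)&\le2e^{-c\|A\|_\HS^2/\|A\|^2}.
\end{aligned}
\end{equation}
Second, Esseen's inequality says that a random vector $S$ of bounded dimension lies in a given ball of bounded radius with probability $O(\int_{\|\theta\|\le1}|\E e(\langle\theta,S\rangle)|\,d\theta)$. Third, by hypercontractivity, a polynomial $Q$ of degree two in independent signs and Gaussians satisfies $\E|Q|^p\ll_p(\E Q^2)^{p/2}$.

\section{Arithmetic structure of invariant subspaces}\label{sec:arith}

\begin{theorem}\label{arith}
Fix $r\ge1$ and $\beta>0$. There are $\alpha,c_0>0$ with the following property. Let $M$ be a $K$-model, $d$ a weight, and $\CY\subset\R^n$ a deterministic subspace of dimension at most $4$. With probability $1-O(e^{-cn})$, the matrix $M$ is \emph{regular for $\CY$} in the following sense.

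Suppose that $|E|\le K\sqrt n$ and $1\le T\le e^{c_0n}$, that $U$ is an $n\times q$ matrix with orthonormal columns, $q\le r$, and that for some $q\times q$ matrix $\Lambda$,
\begin{equation}\label{inv}
\|\Lambda\|\le\alpha\sqrt n,\qquad\big\|P_{\CY^\perp}\big((M-E)U-U\Lambda\big)\big\|\le\alpha\sqrt n/T.
\end{equation}
Then every $u$ in the range of $U$ with $\|u\|\le T\sqrt n$ satisfies
$$\|d_iu_i\|_\T\ge\alpha\min(1,\|u\|/\sqrt n)$$
for all but at most $\beta n$ of the active indices $i$.
\end{theorem}

The theorem combines a lower bound for the least common denominator of \cite{RV08} with a form of no-gaps delocalization \cite{RV16}. For eigenvectors of iid sub-gaussian symmetric matrices, exponential lower bounds on the least common denominator are due to Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1,CJMS2}. We borrow three of their ideas: the comparison with a lazy off-diagonal block, the averaging over the vector (which goes back to Tikhomirov \cite{Tik}), and the control of the small singular values of the block through an inequality like \eqref{negcor} below. The random rounding follows Livshyts \cite{Liv}.

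\subsection{The compressible case}

\begin{lemma}\label{comp}
There is $\gamma=\gamma(K)\in(0,1)$ such that the following holds with probability $1-O(e^{-cn})$. If $\|u\|=1$, $|E|\le K\sqrt n$ and $\|P_{\CY^\perp}(M-E)u\|\le\gamma\sqrt n$, then $\gamma\le\sqrt n|u_i|\le1/\gamma$ for at least $\gamma n$ indices $i$.
\end{lemma}

\begin{proof}
By (M3), for any fixed $\varepsilon>0$, all but $\varepsilon n$ eigenvalues of $F$ are $O_\varepsilon(\sqrt n)$. Let $P$ be the projection orthogonal to $\CY$ and to the remaining eigenvectors. Then $\|P(M-E)\|\ll\sqrt n$ on the event $\|W\|\ll\sqrt n$.

For a fixed unit vector $u$, the linear map $(\epsilon_{ij})\mapsto Wu$ has norm at most $2K$. By (M1), its squared Hilbert--Schmidt norm is at least $n/K^3$. Composing with $P$ lowers this by at most $4K^2(\varepsilon n+4)$. For small $\varepsilon$, \eqref{hw} therefore gives
$$\P(\|P(M-E)u\|\le c\sqrt n)\le e^{-cn}$$
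for each fixed $u$ and $E$.

For small $c'$, the unit vectors with at most $c'n$ nonzero coordinates have a net of any prescribed constant mesh with at most $e^{cn/2}$ points. The values $E/\sqrt n$ have such a net of bounded size. A union bound shows that, for small $\gamma$, every $u$ as in the lemma is at distance $\gg1$ from these sparse vectors. Such a vector has $\gg n$ coordinates of order $n^{-1/2}$ \cite[Lemma 3.4]{RV08}.
\end{proof}

\subsection{The incompressible case}

We now prove Theorem \ref{arith}. In this subsection constants do not depend on $\alpha$. We choose $\alpha$ small at the end, then $c_0$ small in terms of $\alpha$, and then $n$ large.

Let $\beta_0$ be a small constant depending only on $K$, fixed in the proof of Lemma \ref{det}. Put $\beta_1=\gamma\beta_0/(4K)$ and $\rho=\gamma/(4K)$. We may assume that $\beta\le\beta_1/4$, that $\|W\|\ll\sqrt n$, and that the conclusion of Lemma \ref{comp} holds. By \eqref{inv}, that conclusion applies to every unit vector in the range of $U$.

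\medskip\noindent{\it Step 1: a set of spread coordinates.}
There are a set $I_0$ with $|I_0|\le2\beta_0n$ and a set of $O(1)$ exceptional rows with the following property. For every other row $j$, and every unit vector $u$ in the range of $U$,
\begin{equation}\label{spread}
\#\{i\in I_0:\ d_{ji}\ne0,\ \gamma/2\le\sqrt n|u_i|\le2/\gamma\}\ge\beta_1n.
\end{equation}
To see this, take a net of small constant mesh in the unit sphere of the range. With positive probability, a random set $I_0$ of density $\beta_0$ has the required size and contains $\gamma\beta_0n/2$ of the indices given by Lemma \ref{comp}, for each net vector. By (M2), all but $O(1)$ rows are active at $2\beta_1n$ of these indices, again for each net vector. If the mesh is small, passing from a net vector to a neighbouring vector changes at most $\beta_1n$ coordinates by more than $\gamma/(2\sqrt n)$. This gives \eqref{spread}.

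\medskip\noindent{\it Step 2: the first scale at which structure appears.}
Call $u$ \emph{structured} if $\|u\|\ge\rho\sqrt n$ and $\|d'_iu_i\|_\T\le\alpha$ for at least $\beta n$ indices active for $d'$, where $d'$ is either $d$ or a row of $(d_{ij})$.

It suffices to show that the range of $U$ contains no structured vector of norm at most $T\sqrt n$. Indeed, a nonzero vector $u$ with $\|u\|<\rho\sqrt n$ has an integer multiple $Nu$ of norm between $\rho\sqrt n$ and $\sqrt n$, and $\|d_iu_i\|_\T\ge\|Nd_iu_i\|_\T/N$.

Suppose there is a structured vector of norm at most $T\sqrt n$, and choose one of least norm. Redefine $T$ so that this norm is $T\sqrt n$. Then $\rho\le T\le e^{c_0n}$, and \eqref{inv} still holds. After a rotation of $U$, the chosen vector is the first column of $Z_0:=T\sqrt nU$. Let $I_1$ be a set of $\lceil\beta n\rceil$ indices witnessing its structure for $d'$. Put $I=I_0\cup I_1$, so that $|I|\le3\beta_0n$. Let $J$ be the set of non-exceptional rows outside $I$.

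By (M3), the ellipsoid $\{z:z^T(1+F^2/n)z\le\alpha^2n\}$ has volume at least $(c\alpha)^n$. Let $Z=Z_0+Z'$, where the columns of $Z'$ lie in this ellipsoid. We claim that, for a small constant $t_0>0$:
\begin{itemize}
\item[(a)] $\|Z\|_\HS\ll T\sqrt n$;
\item[(b)] $\sum_{i\in I_1}\|d_i'Z_{i1}\|_\T^2\ll\alpha^2n$;
\item[(c)] for all $j\in J$ and all $t\in\R^q$ with $\|t\|\le t_0$,
$$\Gamma_j(t):=\sum_{i\in I}\|d_{ji}(Zt)_i\|_\T^2\gg n\min(T^2\|t\|^2,\alpha^2).$$
\end{itemize}
Properties (a) and (b) are immediate. For (c), first consider $Z_0$. If $T\|t\|\le\rho$, the indices in \eqref{spread} satisfy $T\|t\|\ll|d_{ji}(Z_0t)_i|\le1/2$, so $\Gamma_j(t)^{1/2}\gg T\|t\|\sqrt n$. If $T\|t\|>\rho$ and $\|t\|<1$, then $Z_0t$ is not structured, by minimality. As row $j$ has at least $\beta_1n$ active indices in $I$, we get $\Gamma_j(t)^{1/2}\gg\alpha\sqrt n$. Adding $Z'$ changes $\Gamma_j(t)^{1/2}$ by $O(\alpha\|t\|\sqrt n)$. This is negligible in the first case if $\alpha$ is small, and in the second if $t_0$ is small.

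Round $E+\Lambda$ to a grid of mesh $\alpha\sqrt n/T$, obtaining $\Lambda'$. The matrix $P_\CY(MZ_0-Z_0(E+\Lambda))$ has norm at most $e^{O(n)}$ by (M3). Round it to a unit grid in $\CY^q$, obtaining $Y$. Then \eqref{inv} and the definition of the ellipsoid give
\begin{equation}\label{near}
\|MZ-Z\Lambda'-Y\|_\HS\ll\alpha n.
\end{equation}

We may round $T$ to a power of two in (a)--(c). There are then at most $C^n$ choices for $(q,T,I,I_1,J,d',\Lambda',Y)$. For each choice, let $\CS$ be the deterministic set of matrices satisfying (a)--(c). We have shown that, for some choice, the set of $Z\in\CS$ satisfying \eqref{near} has volume at least $(c\alpha)^{qn}$. We shall prove that for every choice
\begin{equation}\label{vol}
\int_\CS\P(Z\text{ satisfies \eqref{near}})\,dZ\le C^n\alpha^{qn+\beta n}.
\end{equation}
Markov's inequality and a union bound then give a failure probability of at most $C^n\alpha^{\beta n}$. This is less than $e^{-n}$ for small $\alpha$, which proves the theorem.

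\medskip\noindent{\it Step 3: the expected volume.}
Let $H=(d_{ji}\zeta_{ji})_{j\in J,i\in I}$, where the $\zeta_{ji}$ are independent and take the values $0,2,-2$ with probabilities $3/4,1/8,1/8$. Thus $\E e(t\zeta_{ji})=\psi(t)$.

The indicator of \eqref{near} is at most $C^n\exp(-\|MZ-Z\Lambda'-Y\|_\HS^2/\alpha^2n)$. Write the exponential as $\E_\Theta e(\langle\Theta,MZ-Z\Lambda'-Y\rangle)$, where $\Theta$ is an $n\times q$ Gaussian matrix with entries of variance $2/(\pi^2\alpha^2n)$. Average over the signs, take absolute values, and apply \eqref{psi}. With $\Theta_i,Z_i$ denoting rows, the probability in \eqref{vol} is at most
\begin{multline*}
C^n\,\E_\Theta\prod_{i\in I,\,j\in J}\psi\big(d_{ji}(\Theta_i\cdot Z_j+\Theta_j\cdot Z_i)\big)\\
=C^n\,\E_H\exp\Big(-\frac{\|HZ_I\|_\HS^2+\|H^TZ_J\|_\HS^2}{\alpha^2n}\Big).
\end{multline*}

Conditions (b) and (c) involve only $Z_I$. By (a), we may insert the factor $C^n\exp(-\|Z_{I^c}\|_\HS^2/T^2)$ and integrate freely over $Z_{I^c}$. The Gaussian integral leaves $C^nT^{q(n-|I|)}\Omega(Z_I)$, where
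$$\Omega(Z_I):=\E_H\Big[\exp\Big(-\frac{\|HZ_I\|_\HS^2}{\alpha^2n}\Big)\det\Big(1+\frac{T^2H^TH}{\alpha^2n}\Big)^{-q/2}\Big].$$
The matrices $Z_I$ allowed by (a) and (b) have volume at most $C^nT^{q|I|}\alpha^{\beta n}$. This follows by inserting Gaussian factors in the same way, since
$$\int_\R\exp\big(-t^2/T^2-\|d_i't\|_\T^2/\alpha^2\big)\,dt\ll T\alpha\qquad(i\in I_1).$$
So \eqref{vol}, and with it Theorem \ref{arith}, follows from the next lemma.

\begin{lemma}\label{det}
If $Z$ satisfies \textup{(c)}, then $\Omega(Z_I)\le C^n(\alpha/T)^{qn}$.
\end{lemma}

\begin{proof}
Let $h$ be row $j$ of $H$. Let $P$ be an orthogonal projection of rank $k\ge0$ in $\R^I$ such that
\begin{equation}\label{goodrow}
\sum_{i:\,d_{ji}\ne0}P_{ii}\ge k/(4K).
\end{equation}
We first show that, with $c'>0$ depending only on $K$,
\begin{equation}\label{negcor}
\E\exp\big(-\|Z_I^Th\|^2/\alpha^2n-\|Ph\|^2\big)\ll(\alpha/T)^qe^{-c'k}.
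\end{equation}
Put $\Xi(y)=\prod_{i\in I}\psi(d_{ji}y_i)\in[0,1]$. The left side of \eqref{negcor} equals $\E\,\Xi(Z_It+z)$. Here $t\in\R^q$ is Gaussian with coordinates of variance $2/(\pi^2\alpha^2n)$, and $z=\sqrt2Pg/\pi$ for an independent standard Gaussian vector $g$. For each $t$ we have the two bounds
$$\E_z\Xi(Z_It+z)\le\E e^{-\|Ph\|^2}\ll e^{-c''k},\qquad\Xi(Z_It+z)\le e^{-\Gamma_j(t)+2K^2\|z\|^2}.$$
The first follows from \eqref{hw} and \eqref{goodrow}, with $c''=c''(K)$. The second follows from \eqref{psi} and the triangle inequality. For a small constant $\lambda=\lambda(K)$, the inequality $\Xi\le\Xi^{1/2}\Xi^\lambda$ and Cauchy--Schwarz give
$$\E_z\Xi(Z_It+z)\ll e^{-\lambda\Gamma_j(t)}e^{-c''k/2}\big(\E e^{4\lambda K^2\|z\|^2}\big)^{1/2}\ll e^{-\lambda\Gamma_j(t)}e^{-c''k/4}.$$
By (c), $\E_te^{-\lambda\Gamma_j(t)}\ll(\alpha/T)^q+e^{-c\alpha^2n}$. The first term dominates when $c_0$ is small. This proves \eqref{negcor}.

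Now let $P$ be any projection of rank $k$ in $\R^I$. If $\beta_0$ is small, each $i\in I$ is active in at least $n/(2K)$ rows $j\in J$. By averaging, at least $n/(4K)$ rows satisfy \eqref{goodrow}. Apply \eqref{negcor} to these rows, and its case $P=0$ to the others. By independence of the rows,
\begin{equation}\label{tensor}
\E\exp\big(-\|HZ_I\|_\HS^2/\alpha^2n-\|HP\|_\HS^2\big)\le C^n(\alpha/T)^{q|J|}e^{-c'kn/(4K)}.
\end{equation}

Let $\kappa\le1/4$ be a small constant, and let $k(H)$ be the number of singular values of $H$ below $\kappa\sqrt n$. Suppose $k(H)=k\ge1$, and let $Q_0$ be the $|I|\times k$ matrix of the corresponding right singular vectors. Round its entries independently and without bias to the grid $\kappa|I|^{-1/2}\Z$. Since $\|H\|_\HS^2\le4K^2n|I|$, some outcome $Q$ satisfies
$$\|Q-Q_0\|_\HS\le\kappa\sqrt k,\qquad\|HQ\|_\HS^2\ll_K\kappa^2kn.$$
There are at most $(C/\kappa)^{|I|k}$ possible matrices $Q$, with $C$ absolute. At least $k/2$ singular values of $Q$ are at least $1/2$. The projection $P$ onto the corresponding left singular vectors satisfies $\|HP\|_\HS\le2\|HQ\|_\HS$.

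Sum \eqref{tensor} over these projections. Choosing first $\kappa$ and then $\beta_0$ small in terms of $K$, we obtain for all $k\ge0$
\begin{align*}
\E\big[e^{-\|HZ_I\|_\HS^2/\alpha^2n}1_{k(H)=k}\big]&\le(C/\kappa)^{3\beta_0nk}e^{O_K(\kappa^2kn)}C^n(\alpha/T)^{q|J|}e^{-c'kn/(8K)}\\
&\le C^n(\alpha/T)^{q|J|}e^{-ckn}.
\end{align*}
When $k(H)=k$, the determinant factor in $\Omega$ is at most $(\alpha/\kappa T)^{q(|I|-k)}$. If $c_0$ is small, then $(T/\alpha)^q\le e^{cn/2}$, so summing over $k$ gives $\Omega(Z_I)\le C^n(\alpha/T)^{q(|I|+|J|)}$. The lemma follows because $|I|+|J|=n-O(1)$.
\end{proof}

\section{Adding one row: proof of Theorem \ref{row}}\label{sec:row}

\subsection{Preparations}

Put $\nu=1/100$ and $\beta=1/(100K)$, and define
$$j_0=4,\qquad j_{k+1}=j_k+200(j_k+m+1),\qquad r=m+1+j_{100(m+3)}.$$
Take $\alpha,c_0$ from Theorem \ref{arith}. Constants may now depend on $\alpha$. We use three further small constants $c_1,c_2,c_3$, each chosen after the previous ones, and we assume $\delta\ge e^{-c_3n}$.

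Split the active indices of $d$ into fixed sets $I_1,I_2$, each of size at least $n/(3K)$. Let $Y=D(\epsilon-\epsilon')_{I_2}$, where $\epsilon'$ is an independent copy of $\epsilon$. Let $g,g'$ be independent standard Gaussian vectors, and put
$$\CY=\operatorname{span}(x,Y,g,Dg').$$
By Theorem \ref{arith} and Markov's inequality, with probability $1-O(e^{-cn})$ the matrix $M$ satisfies $\|W\|\ll\sqrt n$ and is regular for $\CY$ with conditional probability $1-O(e^{-cn})$. Fix such an $M$. In particular, it is regular for $\R x$.

For $v\in V_0$ with $\|v\|\le1/\delta$, regularity and \eqref{psi} give
$$|\E e(\langle v,X\rangle)|\le e^{-c\min(\|v\|^2,n)}.$$
Part (i) of the theorem now follows from Esseen's inequality. We turn to (ii).

Let $V\supset V_0$ be the span of fewer than $r$ orthonormal eigenvectors with eigenvalues in $[E-1,E+1]$; we shall choose it later. Let $R$ be $(M-E)^{-1}$ on $V^\perp$ and zero on $V$, and put $\sigma=\|R\|_\HS$. We have $\|R\|\le\|G\|\le\sqrt n/\delta$. We may assume that \eqref{event} holds for some value of $X$. As $\|X-x\|\le K\sqrt n$, this gives
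\begin{equation}\label{x}
\|P_Vx\|\ll\sqrt n,\qquad\|Rx\|\ll n/\delta.
\end{equation}
By (M3) and Weyl's inequality,
\begin{equation}\label{bulk}
\text{all but $\beta n+r$ singular values of $R$ are $\gg n^{-1/2}$.}
\end{equation}
In particular $\sigma\gg1$.

\begin{lemma}\label{unstr}
Suppose that $M$ is regular for $\CY$. Let $u=v+Ry$ with $v\in V$, $y\in\CY$ and $\|u\|\le e^{c_0n}$. If
\begin{equation}\label{side}
\|P_Vy\|\le c_1\sqrt n\max\big(\|Ry\|,\min(\|u\|,\sqrt n)\big),
\end{equation}
then $\|d_iu_i\|_\T\ge\frac\alpha4\min(1,\|u\|/\sqrt n)$ for all but $2\beta n$ active indices.
\end{lemma}

\begin{proof}
We have $Ry\perp V$ and $(M-E)Ry=y-P_Vy$. If $\|P_Vy\|<\frac\alpha2\sqrt n\|Ry\|$, then an orthonormal basis of $V+\R\,Ry$ satisfies \eqref{inv} with zero error, and we are done. Otherwise \eqref{side} gives $\|Ry\|\le(2c_1/\alpha)\min(\|u\|,\sqrt n)$. In that case apply regularity to $v\in V$. If $c_1$ is small, Chebyshev's inequality shows that adding $Ry$ spoils at most $\beta n$ further indices.
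\end{proof}

\subsection{Decay of the characteristic function}

For $v\in V$, $\theta\in\R$ and $0\le b\le n^{-1/2}$, define
$$\phi(v,\theta)=\E\,e\big(\langle v,X\rangle+\theta X^TRX+b\langle Rg,X\rangle\big).$$
The last term will allow us to insert a Gaussian factor in $\|RX\|$.

\begin{lemma}\label{fourier}
Let $\|v\|,|\theta|\le e^{c_2n}$. The following hold, with constants independent of $c_2$.
\begin{itemize}
\item[(a)] $|\phi(v,\theta)|\ll\det(1+c\theta^2R^2)^{-1/4}+e^{-cn}$.
\item[(b)] If $\|v\|\ge\sqrt n$, then $|\phi(v,\theta)|\ll e^{-cn}$.
\item[(c)] If $\max(|\theta|,b)\,\sigma\le n^{2\nu}$ and $\|v+2\theta Rx\|\ge n^{3\nu}$, then $|\phi(v,\theta)|\ll_Bn^{-B}$ for every fixed $B$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $c_2,c_3$, all vectors to which we apply Lemma \ref{unstr} have norm at most $e^{c_0n}$, outside an event of probability $O(e^{-cn})$.

(a) We decouple as in \cite{CTV,Ver}. Cauchy--Schwarz in the signs on $I_2$ removes the linear terms and gives
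$$|\phi|^2\le\E_Y\prod_{i\in I_1}|\cos(2\pi\theta d_i(RY)_i)|.$$
By \eqref{hw} and \eqref{bulk}, with probability $1-O(e^{-cn})$ we have $\|RY\|\gg1$ and $\|P_VY\|\le c_1\sqrt n\|RY\|$. The same holds with $g$ in place of $Y$. So Lemma \ref{unstr} applies to multiples of $RY$ and of $Rg$. Using it twice, we get
\begin{align*}
|\phi|^2&\le\E_Ye^{-c\theta^2\|RY\|^2}+O(e^{-cn})
=\E_g\prod_{i\in I_2}\cos^2\big(\pi c'\theta d_i(Rg)_i\big)+O(e^{-cn})\\
&\le\E_ge^{-c''\theta^2\|Rg\|^2}+O(e^{-cn})=\det(1+2c''\theta^2R^2)^{-1/2}+O(e^{-cn}).
\end{align*}

(b) Put $A=\theta DRD$, and let $\kappa>0$ be a small constant. Since $\|\epsilon\|^2=n$,
$$e(\epsilon^TA\epsilon)=e^{\pi\kappa n}\det(\kappa-iA)^{-1/2}\int_{\R^n}e^{-\pi z^T(\kappa-iA)^{-1}z}e(2\langle z,\epsilon\rangle)\,dz.$$
The modulus of the kernel $\det(\kappa-iA)^{-1/2}e^{-\pi z^T(\kappa-iA)^{-1}z}$ equals $\det(1+A^2/\kappa^2)^{1/4}$ times the Gaussian density with covariance $(\kappa+A^2/\kappa)/2\pi$. Hence
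$$|\phi|\le e^{\pi\kappa n}\det(1+A^2/\kappa^2)^{1/4}\,\E\prod_i\Big|\cos\pi\Big(D(v+Ry)+\sqrt{2\kappa/\pi}\,g''\Big)_i\Big|,$$
where $y=2\theta x+bg+\sqrt{2/(\pi\kappa)}\,\theta Dg'$ and $g''$ is another independent standard Gaussian vector.

By (a) and \eqref{bulk}, we may assume that $|\theta|/\sqrt n$ is smaller than any prescribed constant. With probability $1-O(e^{-cn})$, the matrix $M$ is regular for $\CY$ and $g,g',g''$ have norm at most $2\sqrt n$. Then \eqref{x} gives $\|P_Vy\|\le c_1n$. Also $\|v+Ry\|\ge\|v\|\ge\sqrt n$. Lemma \ref{unstr} shows that $D(v+Ry)$ is at distance $\gg\sqrt n$ from $\Z^n$, and for small $\kappa$ this survives the addition of $\sqrt{2\kappa/\pi}\,g''$.

The expectation is therefore $O(e^{-cn})$ with $c$ independent of $\kappa$. Fix $\kappa$ with $\pi\kappa\le c/2$. Since the singular values of $A$ are at most $K^2|\theta|$ times those of $R$, Bernoulli's inequality gives
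$$|\phi|\ll e^{-cn/2}\det(1+c'\theta^2R^2)^{C},$$
where $c'$ is the constant inside the determinant in (a). If this determinant is at most $e^{cn/(4C)}$ we are done, and otherwise (a) applies.

(c) We restrict to a small set of coordinates on which the phase is almost linear, in the spirit of \cite{Ber}. Put $u=v+2\theta Rx$. We have $|\theta|\ll n^{2\nu}$, so \eqref{x} gives \eqref{side} for $y=2\theta x$. By Lemma \ref{unstr} and Markov's inequality, there is a set $J$ of $\lceil n^{1-5\nu}\rceil$ active indices with
$$\|d_iu_i\|_\T\gg n^{3\nu-1/2},\qquad\|Re_i\|^2\ll\sigma^2/n.$$
Up to terms not involving $\epsilon$, the phase is $\langle u,D\epsilon\rangle+Q$, where $Q=\theta\epsilon^TDRD\epsilon+b\langle Rg,D\epsilon\rangle$. Let $Q_J=Q-\E_{\epsilon_J}Q$. Then
$$\E Q_J^2\ll(\theta^2+b^2)\sum_{i\in J}\|Re_i\|^2\ll n^{-\nu}.$$
By hypercontractivity, replacing $e(Q_J)$ by its Taylor polynomial of degree $p-1$ costs $O_p(n^{-p\nu/2})$. This polynomial is a sum of $n^{O(p)}$ monomials in $\epsilon_J$ of degree at most $2p$, whose coefficients have absolute values of bounded expectation. The average over $\epsilon_J$ of one monomial times $e(\langle u,D\epsilon\rangle)$ has modulus at most
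$$\exp\big(-c(|J|-2p)n^{6\nu-1}\big)\le\exp(-c'n^\nu).$$
Taking $p$ large proves (c).
\end{proof}

Let $\sigma^{(p)}$ be the Hilbert--Schmidt norm of $R$ with its $p$ largest singular values removed. The $p$th elementary symmetric function of the eigenvalues of $R^2$ is at least $(\sigma^{(p)})^{2p}/p!$. So (a) implies
\begin{equation}\label{poly}
|\phi(v,\theta)|\ll_p(|\theta|\sigma^{(p)})^{-p/2}+e^{-cn}.
\end{equation}

\subsection{Choosing $V$ and removing the high frequencies}

Let $s_1\ge s_2\ge\cdots$ be the singular values of $G$, and put $\sigma_j^2=\sum_{k>j}s_k^2$.

First suppose that $\sigma_4\ge n^{m+2}$. Take $V=V_0$ and $b=0$. By Esseen's inequality, Lemma \ref{fourier}(b), and \eqref{poly} with $p=4$, the probability of \eqref{event} is
$$\ll\delta^{m+1}\sqrt n\,\big(n^{m/2}/\sigma_4+e^{-cn}\delta^{-m-1}\big)\ll\delta^{m+1}.$$

We may thus assume $\sigma_4<n^{m+2}$. By \eqref{bulk}, $\sigma_j\gg1$ for bounded $j$. Hence some $k<100(m+3)$ satisfies $\sigma_{j_{k+1}}\ge n^{-\nu}\sigma_{j_k}$. Let $V$ be spanned by $V_0$ and by the eigenvectors belonging to those $s_j$ with $j\le j_k$ and $s_j\ge1$. Then $\sigma^2\le\sigma_{j_k}^2+j_k\ll\sigma_{j_k}^2$. Writing $q=\dim V$ and $p=j_{k+1}-j_k$, we have
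\begin{equation}\label{stable}
\sigma^{(p)}\gg n^{-\nu}\sigma,\qquad\nu p/2\ge q+1.
\end{equation}

Put $y=P_VX$ and $s=X^TRX$. Then
$$X^TGX=y^TGy+s,\qquad\|GX\|^2=\|Gy\|^2+\|RX\|^2.$$
Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-4,4]$. On $V\times\R$ define
\begin{align*}
\Psi_0(y,s)&=\chi\Big(\frac{\|P_{V_0}y\|^2}{L^2\delta^2}\Big)\chi\Big(\frac{\|Gy\|^2}{L^2n}\Big)\chi\Big(\frac{(y^TGy+s-w)^2}{L^2\delta^2n}\Big),\\
\Psi_1(y,s)&=\Psi_0(y,s)\big(1-\chi(16L^2\|Gy\|^2/n)\big).
\end{align*}
Their supports have volume $O(\delta^{m+1}n^{(q+1)/2})$. Their derivatives of any fixed order are $O((n/\delta)^{O(1)})$. Also put
$$\omega_1=1-e^{-\|RX\|^2/n},\qquad\tau=\max\big(n^{-2\nu}\sigma,\ n^{-3\nu}\|Rx\|\big)\gg n^{-2\nu}.$$

The probability of \eqref{event} is at most $\E\Psi_0$. It is also $O(\E\Psi_1+\E\omega_1\Psi_0)$, because either $\|Gy\|$ or $\|RX\|$ is at least $\sqrt n/(2L)$. We use the first bound if $\tau>\sqrt n$ and the second if $\tau\le\sqrt n$. Let $(\omega,\Psi)$ denote any of the pairs $(1,\Psi_0)$, $(1,\Psi_1)$, $(\omega_1,\Psi_0)$ that arises in this way. Note that $\sigma\le n^{1/2+2\nu}$ whenever $\omega=\omega_1$.

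The function $\E[\omega\,e(\langle v,y\rangle+\theta s)]$ is either $\phi$ with $b=0$, or the difference between this and $\phi$ with $b=\sqrt2/(\pi\sqrt n)$. In all cases $b\sigma\le n^{2\nu}$. Expand $\E\omega\Psi(y,s)$ by Fourier inversion. We claim that the frequencies outside
$$\CB=\{(v,\theta):\|v\|\le n^{3\nu},\ |\theta|\le1/\tau\}$$
contribute $O(\delta^{m+1})$ in absolute value. There are four ranges.
\begin{itemize}
\item If $\max(\|v\|,|\theta|)>e^{c_2n}$, use $|\phi|\le1$ and $q+2$ integrations by parts in $\widehat\Psi$. The contribution is $O((n/\delta)^{O(1)}e^{-c_2n})$, which suffices for small $c_3$.
\end{itemize}
In the other ranges we use $\|\widehat\Psi\|_\infty\ll\delta^{m+1}n^{(q+1)/2}$. For small $c_2$, the terms $e^{-cn}$ in Lemma \ref{fourier} have exponentially small integral there.
\begin{itemize}
\item If $\|v\|\ge\sqrt n$, use Lemma \ref{fourier}(b).
\item If $\|v\|<\sqrt n$ and $|\theta|\sigma>n^{2\nu}$, then \eqref{poly} and \eqref{stable} bound the integral of $|\phi|$ by $O(n^{q/2+2\nu-\nu p/2})=O(n^{-(q+1)/2})$.
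\item The remaining frequencies outside $\CB$ fill a set of polynomial volume. They satisfy $\|v+2\theta Rx\|\ge n^{3\nu}$, because $v\perp Rx$. So Lemma \ref{fourier}(c) applies.
\end{itemize}

Take a fixed smooth cutoff, rescaled to equal $1$ on $\CB$ and to be supported in $2\CB$. Its inverse Fourier transform is bounded by a constant times the density of $(n^{-3\nu}\zeta,\tau\zeta')$, where $\zeta\in V$ and $\zeta'\in\R$ have independent standard Cauchy coordinates. Since $\omega,\Psi\ge0$, we conclude that
\begin{equation}\label{smooth}
\E\,\omega\Psi(y,s)\ll\E\,\omega h(y,s)+\delta^{m+1},\qquad h(y,s):=\E_{\zeta,\zeta'}\Psi(y+n^{-3\nu}\zeta,\ s+\tau\zeta').
\end{equation}

\subsection{Replacing signs by Gaussians}

Measure $y$ in units of $n^{-3\nu}$ and $s$ in units of $\tau$. In these units $h$ inherits two properties of the Cauchy density: each derivative of fixed order is $O(h)$, and a bounded shift changes $h$ by a bounded factor. Moreover $\sup h\ll\delta^{m+1}n^{O(1)}$. These properties give the Lindeberg argument (compare \cite{MOO}) a relative error.

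By Markov's inequality there is a set $J$ of at least $n/(2K)$ active indices with
$$\|P_Ve_i\|\ll n^{-1/2},\qquad\|Re_i\|\ll\sigma n^{-1/2},\qquad|(Rx)_i|\ll\|Rx\|n^{-1/2}.$$
For $z\in\R^n$ put $X(z)=x+Dz$, $\Delta_i=d_i^2R_{ii}$, and
$$y(z)=P_VX(z),\qquad s(z)=X(z)^TRX(z)-\sum_i\Delta_i(z_i^2-1).$$
Extend $\omega_1$ by substituting $X(z)$ for $X$. At $z=\epsilon$ we recover the previous quantities.

Replace the coordinates $\epsilon_i$, $i\in J$, by standard Gaussians one at a time. The pair $(y,s)$ is affine in $z_i$, and
$$\partial_is=2d_i(Rx)_i+2d_i\sum_{j\ne i}R_{ij}d_jz_j.$$
In our units the slope is $O(n^{3\nu-1/2})$, except with probability $O(\exp(-cn^{2\nu}))$, and it has bounded moments. The $k$th derivative of $\omega_1$ in $z_i$ is $O_k((\sigma/n)^k)=O_k(n^{(2\nu-1/2)k})$.

Signs and Gaussians have the same first three moments. Expand $\omega h$ in $z_i$ with a fourth order remainder. When the slope is $O(n^{3\nu-1/2})$ and $|z_i|\le n^\nu$, the function $h$ varies by only a bounded factor along the segment. In the complementary event use the bound on $\sup h$. Thus one replacement changes $\E\omega h$ by at most
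$$O(n^{12\nu-2})\,\E h+O(n^{-2}\delta^{m+1}),$$
where $\E h$ is computed before that replacement.

Write $\E^g$ for expectation after all the replacements. The case $\omega=1$ shows that every intermediate value of $\E h$ is $O(\E^gh+\delta^{m+1})$. Summing the errors gives
\begin{equation}\label{lind}
\E\omega h\le\E^g\omega h+O\big(n^{12\nu-1}\E^gh+\delta^{m+1}\big).
\end{equation}

\subsection{The Gaussian case}

The next lemma uses a rotation argument of Kane \cite{Kane}.

\begin{lemma}\label{kane}
Let $f$ be a real polynomial of degree at most two and $g$ a standard Gaussian vector, in any dimension. Then $\E[1_{|f(g)|\le t}\|\nabla f(g)\|]\ll t$.
\end{lemma}

\begin{proof}
Put $g_\varphi=g\cos\varphi+g'\sin\varphi$, with $g'$ an independent copy of $g$. The function $\varphi\mapsto f(g_\varphi)$ is constant or takes each value at most four times in a period. Hence
$$\int_0^{2\pi}1_{|f(g_\varphi)|\le t}\,|\partial_\varphi f(g_\varphi)|\,d\varphi\le8t.$$
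Take expectations, noting that $g_\varphi$ and $\partial_\varphi g_\varphi$ are independent standard Gaussian vectors.
\end{proof}

From now on $z_J$ is Gaussian, and the other coordinates of $z$ are signs. Put
$$\tilde y=y(z)+n^{-3\nu}\zeta,\qquad f=\tilde y^TG\tilde y+s(z)+\tau\zeta'-w,\qquad u=G\tilde y+RX(z).$$
Then $\nabla_zf=2(Du-\Delta z)$, where $\Delta$ is the diagonal matrix with entries $\Delta_i$. The functions $\Psi_0,\Psi_1$ vanish at the perturbed point unless the following event occurs:
$$\CA=\big\{\|P_{V_0}\tilde y\|\le2L\delta,\ |f|\le2L\delta\sqrt n,\ \|G\tilde y\|\le2L\sqrt n\big\}.$$

Regularity for $\R x$, with $q=T=1$ and $\Lambda=0$ in Theorem \ref{arith}, gives the following. For every $u'\in\R^n$ and every set $J'$ of at least $n/(5K)$ active indices,
\begin{equation}\label{nogaps}
\dist((M-E)u',\R x)\le\alpha\sqrt n\|u'\|\quad\Longrightarrow\quad\|(Du')_{J'}\|\gg\|u'\|.
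\end{equation}
Applied to $u'\in V_0$, this shows that $P_{V_0}\tilde y$ has a bounded density on $V_0$, conditionally on everything except $z_J$. Using also the randomness of $\zeta'$, we obtain
\begin{equation}\label{crude}
\E^gh\le\P(\CA)\ll\delta^{m+1}\sqrt n/\tau\ll\delta^{m+1}n^{1/2+2\nu}.
\end{equation}
So the error term in \eqref{lind} is $O(\delta^{m+1})$. If $\tau>\sqrt n$, the proof is complete.

Suppose $\tau\le\sqrt n$. Since $\|u\|^2=\|G\tilde y\|^2+\|RX(z)\|^2$, both remaining terms $\E^g\omega h$ are
\begin{equation}\label{last}
\ll\E\big[1_\CA\min(1,\|u\|^2/n)\big].
\end{equation}
Let $\CH=\{z'\in\R^J:P_{V_0}Dz'=0\}$, and let $\nabla_\CH f$ be the projection of the gradient onto $\CH$.

\begin{lemma}\label{grad}
On $\CA$, outside an event of probability $O(e^{-cn})$, we have $\|u\|\ll1+\|\nabla_\CH f\|$.
\end{lemma}

\begin{proof}
We may assume $\|z\|\le2\sqrt n$. For some $v_0\in V_0$,
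$$\nabla_\CH f=2\big(D(u+v_0)-\Delta z\big)_J.$$
Let $t$ be a median of the numbers $|\Delta_i|$, $i\in J$. Split $J$ into sets $J_1,J_2$, each of size at least $n/(5K)$, with $|\Delta_i|\le t$ on $J_1$ and $|\Delta_i|\ge t$ on $J_2$.

We have
$$(M-E)u=(P_V-P_{V_0})\tilde y+x-P_Vx+P_{V^\perp}Dz.$$
On $\CA$, the first term has norm at most $\|G\tilde y\|\ll\sqrt n$. By \eqref{x}, it follows that $(M-E)(u+v_0)$ is within $O(\sqrt n+\|v_0\|)$ of $\R x$. Also $u\perp v_0$. So either $\|u\|\ll1$, or \eqref{nogaps} applies to $u+v_0$ and $J_1$. In both cases,
$$\|u\|\ll1+\|\nabla_\CH f\|+t\sqrt n.$$

It remains to bound $t\sqrt n$. Let $\CS$ be the span of the eigenvectors with eigenvalues within $\alpha\sqrt n$ of $E$. By regularity, no nonzero vector in $\CS$ vanishes at more than $\beta n$ active indices. Hence $\dim\CS\le\beta n+1$. Since $\|RP_{\CS^\perp}Dz\|\ll1$, the vector $u+v_0$ is within $O(1)$ of $\CS+RP_{\CS^\perp}x$. Therefore
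$$\tfrac12\|\nabla_\CH f\|\ge\dist\big((\Delta z)_{J_2},\CS'\big)-O(1)$$
for a deterministic subspace $\CS'\subset\R^{J_2}$ of dimension at most $\beta n+2\le|J_2|/2$. The Gaussian vector $(\Delta z)_{J_2}$ has covariance at least $t^2$ times the identity. So the distance is $\gg t\sqrt n$ with probability $1-O(e^{-cn})$.
\end{proof}

By Lemma \ref{grad}, the quantity \eqref{last} is
$$\ll n^{-1}\P(\CA)+e^{-cn}+n^{-1/2}\,\E\big[1_\CA\|\nabla_\CH f\|\big].$$
The first two terms are $O(\delta^{m+1})$, by \eqref{crude} and the choice of $c_3$. For the third, condition on everything except the component of $z_J$ in $\CH$. This fixes $P_{V_0}\tilde y$, and $\|P_{V_0}\tilde y\|\le2L\delta$ has probability $O(\delta^m)$. By Lemma \ref{kane}, the conditional expectation of $1_{|f|\le2L\delta\sqrt n}\|\nabla_\CH f\|$ is $O(\delta\sqrt n)$. So the third term is $O(\delta^{m+1})$ as well. Together with \eqref{smooth} and \eqref{lind}, this proves Theorem \ref{row}, and hence Theorem \ref{main}. \qed

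\section{Extreme eigenvalues: proof of Theorem \ref{counter}}

Let $\xi$ be integer valued, with $\P(\xi=t)$ proportional to $(1+|t|)^{-p-2}$. Rescaling to variance one changes the gaps by a constant factor, which will be immaterial. Fix a large integer $k$, and write
$$M_n=\begin{pmatrix}A&X^T\\X&M'\end{pmatrix},$$
where $A$ is $2\times2$. We shall produce two large eigenvalues that agree to high order in perturbation theory.

Choose disjoint sets $B_0,\dots,B_k$ of seven indices of $M'$ each, and a two-element subset $B_j^0$ of each $B_j$. Write $B_{>j}=\bigcup_{j'>j}B_{j'}$ and $B=\bigcup_jB_j$. Call the entries of $M'$ in $B\times B$, and the rows of $X$ in $B$, \emph{free}. With probability at least $1/2$, all the other entries of $X$ and $M'$ are at most $n^2$ in absolute value. Fix such values.

\begin{lemma}\label{krylov}
The free entries can be given integer values of size $n^{O_k(1)}$ such that $X^T(M')^jX$ is a multiple of the identity for all $0\le j\le2k+1$.
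\end{lemma}

\begin{proof}
Put $X_j=(M')^jX$. We arrange inductively that $X_j$ vanishes on $B_{>j}$, that it equals the identity on $B_j^0$, that $X_j^TX_j$ is scalar, and that $X_j^TM'X_j=0$.

Suppose that the rows of $X_j$ outside $B_j\cup B_{>j}$ are determined, and that the other rows can be prescribed as arbitrary integer vectors. This is the case for $j=0$. Prescribe zero on $B_{>j}$ and the identity on $B_j^0$. Five rows remain. One row of the form $(1,a)$ cancels the off-diagonal entry of $X_j^TX_j$. By Lagrange's four square theorem, four rows of the form $(a,0)$ or $(0,a)$ then equalize the diagonal entries.

Next set to zero the entries of $M'$ between $B_j\setminus B_j^0$ and $B_j\cup B_{>j}$. Choose the symmetric block on $B_j^0\times B_j^0$ so that $X_j^TM'X_j=0$. This is possible because $X_j$ vanishes on $B_{>j}$ and is the identity on $B_j^0$.

The rows of $X_{j+1}=M'X_j$ outside $B_{>j}$ are now determined. Its rows in $B_{>j}$ can be prescribed by choosing the entries of $M'$ in $B_{>j}\times B_j^0$. None of these choices alters $X_0,\dots,X_j$, so the induction continues. Each of the $k+1$ stages involves integers of polynomial size.
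\end{proof}

The free entries take the values of Lemma \ref{krylov} with probability at least $n^{-C_k}$, for some constant $C_k$. We may enlarge $C_k$ so that then $\|X\|,\|M'\|\le n^{C_k}$. Let $T=n^a$, where $a$ is an integer that is large in terms of $k$, $p$ and $C_k$. Require also that $A$ is $T$ times the identity. Altogether these events have probability at least $T^{-2p-5}$.

By Weyl's inequality, $\lambda_{n-1}$ and $\lambda_n$ lie in $[T/2,2T]$. By the Schur complement formula, both solve
$$\det\big(T-\lambda+X^T(\lambda-M')^{-1}X\big)=0.$$
On this interval, the Neumann series and Lemma \ref{krylov} show that $X^T(\lambda-M')^{-1}X$ is within $T^{-2k-2}$, in norm, of a scalar $h(\lambda)$. Here $h$ is the sum of the first $2k+2$ terms of the series, and $|h'|\le1/2$. Hence $|\lambda-T-h(\lambda)|\le T^{-2k-2}$ at both eigenvalues, and so
$$\delta_{n-1}\le4T^{-2k-2}.$$
With $\delta=T^{-2k}=n^{-2ak}$, we conclude that $\P(\delta_{n-1}\le\delta n^{-1/2})\ge\delta^{(2p+5)/(2k)}$ for large $n$. It remains to choose $k\ge(2p+5)/(2\varepsilon)$. \qed

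\end{document}
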